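\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathsf T}
\newcommand{\F}{\mathrm F}
\newcommand{\D}{\mathrm D}
\newcommand{\LL}{\mathsf L}
\newcommand{\Lv}{\mathcal L}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\cpi}{C_{\mathsf{PI}}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\conv}{conv}
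\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\polylog}{polylog}

\title{Subquadratic mixing of Dikin walks on polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For exponential sampling from a polytope in $\R^d$, Kook proved that the Dikin walk with the Lee--Sidford metric mixes from a warm start in $\Ot(d^{9/4})$ steps. This has since been improved to the conjectured $\Ot(d^2)$.

We show that $d^2$ is optimal for that metric but not for the Dikin walk. If the Lewis weights are regularized by a constant-factor approximation of the target's inverse covariance, the walk mixes in $\Ot(d^{4/3})$ steps. This exponent is optimal over all strengths of the regularizer and all step sizes. With momentum, the number of Lewis-weight computations drops to $\Ot(d)$, and to $\Ot(d^{3/2})$ when nothing is known about the covariance. All bounds are polylogarithmic in the number of constraints, the warmness and the inverse accuracy. The main new ingredient, proved by barycentric subdivision, is that the constraints near a typical point of an isotropic polytope essentially span a subspace of low dimension.
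\end{abstract}

\tableofcontents

\section{Introduction}

Let $\K=\{x\in\R^d:Ax\ge b\}$ be a bounded polytope with nonempty interior, described by $m$ inequalities with nonzero rows $a_i$. We want a sample within distance $\eps\in(0,1/2)$ of the exponential distribution $\pi\propto e^{-\langle\theta,x\rangle}\mathbf 1_\K$. We are given an \emph{$M$-warm start}, that is, a draw from some $\pi_0\le M\pi$. Throughout, $\Ot$ hides powers of $\LL:=\log(mM/\eps)$.

\paragraph{The Dikin walk.}
Fix a local metric $g$ on $\inter\K$ and a step size $\eta>0$. From $x$, the walk proposes $x'\sim\gamma_x:=\mathsf N(x,\eta^2g(x)^{-1})$ and accepts with probability
\[
\min\Bigl\{1,\frac{\pi(x')\gamma_{x'}(x)}{\pi(x)\gamma_x(x')}\Bigr\}.
\]
Proposals outside $\inter\K$ are rejected. We use the $\frac12$-lazy version and write $\pi_N$ for its law after $N$ steps. A radius $r$ and a scaling $L$ of the metric, as in \cite{Kook26}, amount to $\eta=r/\sqrt{Ld}$.

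\paragraph{The dimension-square bound.}
Kannan and Narayanan \cite{KN12} introduced the walk and proved a bound of $\Ot(md)$ for the logarithmic barrier. Chen, Dwivedi, Wainwright and Yu \cite{CDWY18} obtained $\Ot(d^{5/2})$ with Lewis-type weights and conjectured $\Ot(d^2)$. Building on \cite{LS19,LLV20,KV24}, Kook \cite{Kook26} reached $\Ot(d^{9/4})$ for the Lee--Sidford (LS) metric. The bound $\Ot(d^2)$ was then obtained by Chen and Kook \cite{CK26}, and concurrently by Lu \cite{Lu26} and by Song and Zhang \cite{SZ26}. To our knowledge it is the best bound for an interior-point sampler whose dependence on $m$ is polylogarithmic.

\paragraph{Other interior-point samplers.}
Exact Riemannian Hamiltonian Monte Carlo (RHMC) is known to mix in $\Ot(md^{2/3})$ trajectories with the logarithmic barrier \cite{LV18}, and in $\Ot(m^{1/3}d^{4/3})$ with Lewis weights \cite{GKV24}. For the uniform distribution, Gu, Shi, Tian and Yang \cite{GSTY26} gave a proximal sampler with $\Ot(m)$ iterations. It needs neither a warm start nor rounding.

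\subsection{Results}

Write $s_i(x)=a_i^\T x-b_i$, and let $A_x$ have rows $a_{x,i}=a_i/s_i(x)$. Put $p=4+2\log m$ and $q=p/2-1$. For a constant matrix $R\succeq0$, the \emph{regularized LS metric} is defined by
\begin{equation}\label{eq:metric}
g_R(x)=R+A_x^\T\Diag(v)A_x,\qquad v_i=\bigl(a_{x,i}^\T\,g_R(x)^{-1}a_{x,i}\bigr)^{q}.
\end{equation}
For $R=0$ this is the LS metric $g_0$ of \cite{Kook26}. The regularized walks of \cite{MV23,JC24} also add a constant matrix to the metric. Here $R$ enters the equation for the weights as well, as it does for ridge leverage scores \cite{CMM17}. This switches off the distant constraints.

Let $C_0,C_1$ be suitable universal constants. We call a pair $(j,R)$ \emph{admissible} in either of two cases:
\begin{enumerate}
\item[(i)] $j=d$ and $R=0$;
\item[(ii)] $R=(C_1d/j)^2\,\Sigma^{-1}$, where $\Sigma\preceq\cov\pi\preceq\Lambda\Sigma$ and $j$ is an integer with $(\Lambda d^2)^{1/3}+C_0\LL^2\le j\le d$.
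\end{enumerate}
If $\Lambda=O(1)$, there is always an admissible pair with $j=\Ot(d^{2/3})$.

\begin{thm}[Sampling from a warm start]\label{thm:main}
Let $(j,R)$ be admissible. The lazy Dikin walk with metric $g_R$ and step size $\eta=c\,j^{-1/2}\log^{-9/2}m$ satisfies $\chi^2(\pi_N\,\|\,\pi)\le\eps$ for
\[
N\ge C\,j^2\log^{10}m\,\log\frac M\eps ,
\]
where $c,C>0$ are universal. In particular, for every polytope and every exponential target, a constant-factor approximation of $\cov\pi$ gives mixing in $\Ot(d^{4/3})$ steps.
\end{thm}

The matrix $\Sigma$ is computed once and serves for all samples. It can come from a rounding algorithm \cite{JLLV26,LPST26} or from $\Ot(d)$ independent samples. When $M=O(1)$, one may also take $\Sigma=\cov\pi_0/M$, with $\Lambda=12M^3$. Indeed, $\cov\pi_0\preceq M\cov\pi$. Conversely, a log-concave density on $\R$ of variance $1$ is at most $1$, and a density bounded by $M$ has variance at least $1/(12M^2)$.

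The next result shows that the metric had to change, and that our analysis of the new metric is tight. Note that the covariance of the cube is a multiple of $I$.

\begin{thm}[Lower bounds]\label{thm:lower}
Let $d$ exceed a universal constant, and use any exponent $p\ge4$ in \eqref{eq:metric}. For every $\lambda\ge0$, the cube $[0,1]^d$ has a description by $3d-1$ inequalities with the following property. For the uniform target, a fixed $2$-warm start and every step size $\eta>0$, the Dikin walk with metric $g_{\lambda I}$ needs at least
\[
\frac{c\,d^{4/3}}{p^2\log d}\ \text{ steps},\qquad\text{and at least }\ \frac{c\,d^{2}}{p^2\log d}\ \text{ steps if }\lambda=0,
\]
to come within total variation distance $1/8$ of $\pi$.
\end{thm}

Both barriers can be passed by keeping the direction of motion from one step to the next.

\begin{thm}[Sampling with momentum]\label{thm:hmc}
Let $(j,R)$ be admissible. RHMC in the metric $g_R$, with exponentially distributed integration times, comes within total variation distance $\eps$ of $\pi$ in $\Ot(j)$ trajectories. It can be implemented to the same accuracy with $\Ot(j^{3/2})$ evaluations of the Hamiltonian vector field. Thus
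\begin{itemize}
\item $\Ot(d^{3/2})$ evaluations suffice with the LS metric $g_0$, with no rounding;
\item $\Ot(d)$ evaluations suffice given a constant-factor approximation of $\cov\pi$.
\end{itemize}
\end{thm}

As in \cite{Kook26}, we count steps and treat the weights as exact. A typical Dikin step and an evaluation of the vector field both cost $\Ot(md^{\omega-1})$ operations, where $\omega$ is the matrix multiplication exponent (Remark~\ref{rem:cost}).

\subsection{Technical overview}

We ignore logarithms, and assume that $\pi$ is isotropic and $R=\lambda I$.

\paragraph{The total weight replaces the dimension.}
Each factor of $d$ in the $d^2$ bound comes from the fact that Lewis weights sum to $d$. One factor is $\eta^{-2}$ and the other is isoperimetric. Regularized weights have a sum $\kappa(x)$ that can be much smaller. We show that the Metropolis filter tolerates $\eta^{-2}\approx\kappa$, while the isoperimetric factor becomes $\lambda+\kappa$. The walk therefore takes $\kappa(\lambda+\kappa)$ steps.

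\paragraph{Few constraints are close.}
The main point is that $\kappa(x)\lesssim d/\sqrt\lambda$ at most points, as one would guess from the cube. Taking $\lambda=d^{2/3}$ then gives $d^{4/3}$. If $\kappa(x)$ is large, then $x$ lies in a cap of $\K$ whose measure stays exponentially small even after the cap is made about $\sqrt\lambda$ times deeper. We bound the union of all such caps by following the barycentric subdivision for only $j\approx d/\sqrt\lambda$ levels. There are at most $m^j$ partial flags of that length, which is why $m$ enters only through $\log m$. Subdivisions into simplices have been used for related volume estimates in \cite{BSW18,FPT20}.

\paragraph{Redundant constraints.}
For the lower bound we give each facet $y_i\ge0$ of the cube a redundant twin, slightly tilted in one common direction. Lewis weights cannot tell a facet from its twin. The tilts add up and make the metric too large in that direction by a factor $\kappa$. Redundant constraints on cubes are also known to slow down path following \cite{DNT08}.

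\paragraph{Momentum.}
A duality argument shows that $\lambda+\kappa$ Hamiltonian trajectories of unit duration suffice. It follows the approach to hypocoercivity through second-order lifts \cite{CLW23,EL24}. The weights are holomorphic, so each trajectory can be integrated to high accuracy in $\sqrt\kappa$ steps. High-order solvers were used for a similar purpose in \cite{LV18}.

\subsection{Discussion}

The statement one would like most is a bound of $\Ot(d)$ for the Dikin walk itself, with a metric computed from $(A,b)$ alone. We do not prove this. Theorem~\ref{thm:lower} rules it out for $g_0$ and for every multiple of $(\cov\pi)^{-1}$ as regularizer. Theorem~\ref{thm:hmc} reaches $\Ot(d)$ only with both momentum and $\Sigma$. Also, case (ii) of Theorem~\ref{thm:main} is a warm-start bound and not a spectral gap, and we do not treat cold starts. In particular, Theorem~\ref{thm:hmc} without rounding improves on the iteration count of \cite{GSTY26} only when $m\gg d^{3/2}$ and a warm start is available.

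\section{Preliminaries}

The letters $c,C$ and the symbol $\lesssim$ refer to universal constants. We write $|\cdot|$ for the Euclidean norm, and $\|y\|_w^2=\sum_iw_i|y_i|^2$. Note that $m\ge d+1$. Put $\Theta(x)=\langle\theta,x\rangle-\min_\K\langle\theta,\cdot\rangle$. Shrinking $\K$ by a factor $2$ about a minimizer of $\Theta$ gives
\begin{equation}\label{eq:theta}
\E_\pi e^{\Theta/2}\le2^d .
\end{equation}

\subsection{Isoperimetry and conductance}

\begin{lem}\label{lem:known}
Let $X\in\R^n$ be log-concave with nonsingular covariance.
\begin{enumerate}
\item[(a)] \cite{Kla23} Its Poincar\'e constant is at most $C\log(n+1)\,\|\cov X\|$.
\item[(b)] \cite{KL25} Its density is at most $C^n(\det\cov X)^{-1/2}$.
\item[(c)] \cite{CCSW22,KO25} Suppose its Poincar\'e constant is at most $1$, and let $Y=X+Z$ with $Z\sim\mathsf N(0,I)$ independent. Then $\E\Var(f(X)\mid Y)\ge\frac12\Var f(X)$ for all $f\in L^2$.
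\end{enumerate}
\end{lem}

\begin{lem}[{\cite[Corollary 1.5]{LS93}}]\label{lem:LS}
Let $P$ be lazy and $\pi$-reversible, and let $0<s<1/2$. Suppose $\int_BP(x,B^c)\,d\pi\ge\Phi\cdot(\pi(B)-s)$ whenever $\pi(B)\le1/2$. Then $\dtv(\pi_0P^N,\pi)\le Ms+M(1-\Phi^2/2)^N$.
\end{lem}

Let $\cpi$ be the Poincar\'e constant of $\pi$. Define
\[
\mathsf n_x(h)=\max\bigl\{|h|/\sqrt{\cpi},\ \|A_xh\|_\infty\bigr\},
\]
and let $\mathsf n_x^*$ be the dual norm. The following lemma is a version of the mixed isoperimetry of Jiang and Chen \cite{JC24}. We prove it in \S\ref{app:iso}.

\begin{lem}\label{lem:iso}
(a) Let $B_1,B_2,B_3$ partition $\inter\K$, and let $0<\varrho\le1$. If $\mathsf n_x(x'-x)\ge\varrho$ for all $x\in B_1$ and $x'\in B_2$, then $\pi(B_3)\ge c\varrho\,\pi(B_1)\pi(B_2)$.

(b) For $1<r\le2$ and $\phi\in C_c^\infty(\inter\K)$, we have $\|\phi-\med\phi\|_{L^r(\pi)}\lesssim\|\mathsf n_x^*(\nabla\phi)\|_{L^r(\pi)}$.
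\end{lem}

\subsection{Calculus of regularized Lewis weights}

We abbreviate $g=g_R$. For fixed $x$, consider
\[
v\mapsto\log\det\bigl(R+A_x^\T\Diag(v)A_x\bigr)-\frac q{q+1}\sum_iv_i^{1+1/q}\qquad(v\ge0).
\]
This function is strictly concave where finite, and tends to $-\infty$ at infinity. Its $i$th partial derivative is $a_{x,i}^\T g^{-1}a_{x,i}-v_i^{1/q}$, which is positive when $v_i=0$. So \eqref{eq:metric} has exactly one solution, and it is positive. The construction is affine-invariant when $R$ is transformed as a quadratic form.

Let $U$ have rows $u_i=v_i^{1/2}g^{-1/2}a_{x,i}$, and put $\hat u_i=u_i/|u_i|$ and $w_i=|u_i|^2$. Then $U^\T U\preceq I$, so $w_i\le1$. By \eqref{eq:metric},
\begin{equation}\label{eq:basic}
a_{x,i}^\T g^{-1}a_{x,i}=w_i^{2/p}\le1,\qquad w_i\le v_i=w_i^{1-2/p}\le1 .
\end{equation}
The \emph{total weight} is $\kappa(x)=\sum_iw_i\le d$. Since $m^{2/p}\le e$, treating $w_i\ge1/m$ and $w_i<1/m$ separately gives
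\begin{equation}\label{eq:sumv}
\sum_iv_i\le e\,(\kappa(x)+1).
\end{equation}
For scalars $y_i$ and vectors $f_i$, real or complex, $U^\T U\preceq I$ also gives
\begin{equation}\label{eq:frame}
\Bigl|\sum_iy_iu_i\Bigr|\le|y|,\qquad
\Bigl\|\sum_iu_if_i^\T\Bigr\|_\F^2\le\sum_i|f_i|^2,\qquad
\Bigl\|\sum_iy_iu_iu_i^\T\Bigr\|_\F\le\|y\|_w .
\end{equation}
The last matrix has operator norm at most $\|y\|_\infty$. As in \cite{LS19}, we use mixed norms:
\[
\|y\|_*=\max\{\|y\|_\infty,\|y\|_w\},\qquad |h|_x=\max\{\|A_xh\|_\infty,\|A_xh\|_v\}.
\]
By \eqref{eq:basic}, $\|A_xh\|_*\le|h|_x\le\|h\|_{g(x)}$.

Let $S_{il}=\langle\hat u_i,u_l\rangle^2$. The rows of $S$ sum to at most $1$, and $S_{il}\le w_l$. By Cauchy--Schwarz, $\|Sy\|_\infty\le\|y\|_w$. Moreover $\Diag(w)S$ is the entrywise square of $UU^\T$, so $S$ is self-adjoint on $\ell^2(w)$ with spectrum in $[0,1]$. If $(I+qS)y=y_0$, then $\|y\|_w\le\|y_0\|_w$ and $\|y\|_\infty\le\|y_0\|_\infty+q\|y\|_w$. Hence
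\begin{equation}\label{eq:resolvent}
\|(I+qS)^{-1}y_0\|_*\le\tfrac p2\|y_0\|_* .
\end{equation}

Finally, put $z_i(x)=\log(v_i/s_i(x)^2)$, so that $g=R+\sum_ie^{z_i}a_ia_i^\T$.

\begin{lem}\label{lem:hol}
Let $r_0=c_0p^{-4}$ for a small universal $c_0$, and take all norms at $x$. The map $h\mapsto z(x+h)$ extends holomorphically to $\{h\in\mathbb C^d:|h|_x\le2r_0\}$, where
\[
\|z(x+h)-z(x)\|_*\le2p^2|h|_x .
\]
For $|h|_x\le r_0$ and any direction $f$,
\[
\|\D z(x+h)[f]\|_*\lesssim p^2|f|_x,\qquad \|\D^2z(x+h)[f,f]\|_*\lesssim p^6|f|_x^2 .
\]
\end{lem}

\begin{proof}
Normalize $g(x)=I$. For $y\in\mathbb C^m$ with $\|y\|_*\le1/10$, put
\[
E(y)=\sum_i(e^{y_i}-1)u_iu_i^\T,\qquad \Psi_i(y)=\log\bigl(\hat u_i^\T(I+E(y))^{-1}\hat u_i\bigr).
\]
By \eqref{eq:frame}, $\|E\|_\F\le1.1\|y\|_*$. Also $|\Psi_i|\le2|E\hat u_i|$ and $\sum_iw_i|E\hat u_i|^2\le\|E\|_\F^2$. Hence $\|\Psi(y)\|_*\le3\|y\|_*$. Since $\D\Psi(0)=-S$, Cauchy's estimate shows that $\mathcal R(y)=\Psi(y)+Sy$ satisfies $\|\D\mathcal R(y)\|_{*\to*}\lesssim\|y\|_*$ for $\|y\|_*\le1/20$.

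Equation \eqref{eq:metric} says that $z_i=q\log(a_i^\T g^{-1}a_i)-p\log s_i$. For $y=z(x+h)-z(x)$ it becomes
\begin{equation}\label{eq:fixed}
y=q\Psi(y)-p\log(1+A_xh),
\end{equation}
or equivalently $y=(I+qS)^{-1}\bigl(q\mathcal R(y)-p\log(1+A_xh)\bigr)$. By \eqref{eq:resolvent}, the last expression is a $\frac12$-contraction in $y$ on a ball $\|y\|_*\le c/p^2$. It sends $0$ to a vector of norm at most $p^2|h|_x$. For $c_0$ small, the iterates therefore converge uniformly to a holomorphic solution with $\|y\|_*\le2p^2|h|_x$. For real $h$ this solution is real, so it is the solution of \eqref{eq:metric}. The derivative bounds are Cauchy's estimates.
\end{proof}

\begin{rem}\label{rem:cost}
Evaluating $\Psi$ or multiplying by $S$ costs $O(md^{\omega-1})$ operations, and $I+qS$ has condition number at most $p$ on $\ell^2(w)$. So the iteration above updates the weights to accuracy $\delta$ with $\polylog(m/\delta)$ such products. Since $\D z(x)=-p(I+qS)^{-1}A_x$, the same cost covers any combination $\sum_i\alpha_i\nabla z_i$. This is all that the Hamiltonian vector field requires.
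\end{rem}

\section{The total weight at a typical point}

\begin{prop}\label{prop:weight}
There is a universal $C_1$ such that, if $\cov\pi\succeq I$, $j\in\{1,\dots,d\}$ and $R=(C_1d/j)^2I$, then
\[
\pi\{x:\kappa(x)>Cj\log m\}\le8e^{-j}.
\]
\end{prop}

\subsection{Large weight forces a small cap}

\begin{lem}\label{lem:cap}
Let $\cov\pi\succeq I$ and $R=\lambda I$ with $\lambda>0$. Suppose $\kappa(x)>2n+1$ for an integer $n\ge1$. Then there is an affine function $\ell\ge0$ on $\K$ with $\ell(x)=1$ and
\[
\pi\{\ell\le T\}\le(CT/\sqrt\lambda)^n\qquad\text{for all }T>0.
\]
\end{lem}

\begin{proof}
Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $A_x^\T\Diag(v)A_x$, so that $\kappa(x)=\sum_l\mu_l/(\lambda+\mu_l)$. For a subspace $\mathcal V$ of dimension at most $n$, Ky Fan's principle and \eqref{eq:sumv} give
\[
\kappa(x)\le n+\frac1\lambda\sum_{l>n}\mu_l
\le n+\frac1\lambda\sum_iv_i\operatorname{dist}(a_{x,i},\mathcal V)^2
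\le n+\frac{e(\kappa(x)+1)}\lambda\max_i\operatorname{dist}(a_{x,i},\mathcal V)^2 .
\]
As $\kappa(x)>2n+1$, the maximum exceeds $\lambda/(2e)$. We can therefore choose $i_1,\dots,i_n$ greedily so that the Gram determinant of $a_{x,i_1},\dots,a_{x,i_n}$ is at least $(\lambda/2e)^n$.

For $X\sim\pi$, the vector $(s_{i_l}(X)/s_{i_l}(x))_{l\le n}$ is log-concave and nonnegative. Its covariance dominates that Gram matrix, so by Lemma~\ref{lem:known}(b) its density is at most $(C/\sqrt\lambda)^n$. Take $\ell=\frac1n\sum_ls_{i_l}/s_{i_l}(x)$. On $\{\ell\le T\}$ the vector lies in a simplex of volume $(nT)^n/n!\le(eT)^n$.
\end{proof}

\subsection{The union of small caps}

\begin{lem}\label{lem:flag}
Let $Q\subset\R^d$ be a full-dimensional polytope with at most $m'$ facets. Let $j\in\{1,\dots,d\}$ and $t>0$. Let $W$ be the set of $x\in Q$ for which some affine $\ell\ge0$ on $Q$ satisfies
\[
\ell(x)=1\qquad\text{and}\qquad\vol\bigl(Q\cap\{\ell\le16d/j\}\bigr)\le t .
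\]
Then $W$ is contained in a set of volume at most $2e^{-j}\vol Q+4\bigl((2ed)^3m'\bigr)^jt$.
\end{lem}

\begin{proof}
For a flag of faces $Q=F_0\supset F_1\supset\dots\supset F_d$, let $c_l$ be the centroid of $F_l$. The simplices $\conv(c_0,\dots,c_d)$ triangulate $Q$. Write $x=\sum_l\beta_lc_l$ in the simplex that contains $x$.

For uniform $x\in Q$, the vector $\beta$ is uniform on the standard simplex. Thus $(\beta_0,\dots,\beta_{j-1})$ has density at most $d^j$. It follows that
\[
\mathbb P\Bigl(\sum_{l<j}\beta_l\le a\Bigr)\le\frac{(da)^j}{j!}\qquad\text{and}\qquad\E\prod_{l<j}\beta_l^{-1/2}\le(2d)^j .
\]
So, outside a set of volume $2e^{-j}\vol Q$,
\begin{equation}\label{eq:regular}
\sum_{l<j}\beta_l\ge\frac j{e^2d},\qquad\prod_{l<j}\beta_l\ge(2ed)^{-2j}.
\end{equation}

Let $x\in W$ satisfy \eqref{eq:regular}, with witness $\ell$. Since $\sum_l\beta_l\ell(c_l)=1$ and $\ell\ge0$, some $i<j$ has $\ell(c_i)\le e^2d/j$. The iterated pyramid $D=\conv(c_0,\dots,c_{i-1},F_i)$ contains $x$. A uniform point of $D$ has the form
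\[
X=\sum_{l<i}\alpha_lc_l+\Bigl(1-\sum_{l<i}\alpha_l\Bigr)Y .
\]
Here $Y$ is uniform on $F_i$, and $\alpha$ is independent of $Y$ with density $\frac{d!}{(d-i)!}(1-\sum_l\alpha_l)^{d-i}$.

This density is at least $\frac12$ on the box $\{0\le\alpha_l\le\beta_l/(2d)\text{ for all }l<i\}$. By \eqref{eq:regular}, the box has probability at least $\frac12(2ed)^{-3j}$. Also $\E\ell(Y)=\ell(c_i)$, so $\ell(Y)\le2e^2d/j$ with probability at least $\frac12$. When both events occur, $\ell(X)\le1+2e^2d/j\le16d/j$. Hence $\vol D\le4(2ed)^{3j}t$.

The set $D$ depends only on $(F_0,\dots,F_i)$. Each $F_{l+1}$ is the intersection of $F_l$ with a facet of $Q$, so there are at most $(m')^j$ such partial flags with $i<j$. Summing over those with $\vol D\le4(2ed)^{3j}t$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
Let $n=\lceil C'j\log m\rceil$ and $W=\{\kappa>2n+1\}$. Choose $C_1$ so that, for $T=16d/j$, the caps of Lemma~\ref{lem:cap} have $\pi$-measure at most $e^{-n}$. By \eqref{eq:theta}, $\pi\{\Theta\ge4d\}\le e^{-d}\le e^{-j}$.

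The rest of $\K$ is covered, up to a null set, by at most $4d$ full-dimensional slabs $Q_a=\K\cap\{a\le\Theta\le a+1\}$ with disjoint interiors. Each has at most $m+2$ facets, and on $Q_a$ the density of $\pi$ lies in an interval $[\rho_a/e,\rho_a]$. Lemma~\ref{lem:flag} with $t=e^{1-n}/\rho_a$ gives
\[
\pi(W\cap Q_a)\le2e^{1-j}\pi(Q_a)+4\bigl((2ed)^3(m+2)\bigr)^je^{1-n}.
\]
For $C'$ large, the last terms sum to at most $e^{-j}$. Hence $\pi(W)\le(2e+2)e^{-j}\le8e^{-j}$.
\end{proof}

For an admissible pair, choose coordinates in which $\Sigma=I$; in case (i) any coordinates will do. Write $R=\lambda I$, and set
\[
\bar\nu(x)=\lambda\cpi+e(\kappa(x)+1),\qquad\delta_0=8e^{-C_0\LL^2}.
\]
The function $\bar\nu$ plays the role of the symmetry parameter of \cite{LLV20}.

\begin{cor}\label{cor:typical}
There is a universal $C_2$ such that $k:=C_2j\log m$ satisfies $k\ge p$ and
\[
\|h\|_{g(x)}^2\le\bar\nu(x)\,\mathsf n_x(h)^2,\qquad\pi\{\bar\nu>k\}\le\delta_0,\qquad\bar\nu\le k+3d .
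\]
\end{cor}

\begin{proof}
The first bound follows from \eqref{eq:sumv}. In case (i), $\bar\nu\le e(d+1)\le k$ everywhere. In case (ii), Lemma~\ref{lem:known}(a) gives $\lambda\cpi\lesssim\Lambda d^2j^{-2}\log m\le j\log m$. Now use Proposition~\ref{prop:weight} and $\kappa\le d$.
\end{proof}

\section{Mixing of the Dikin walk}

\subsection{The Metropolis filter}

For a vector field $F$ on $\R^d$, write $\partial^*F=\langle h,F\rangle-\Div F$. If $F$ is Lipschitz with compact support and $h\sim\mathsf N(0,I)$, then
\begin{equation}\label{eq:skor}
\E(\partial^*F)^2\le\E|F|^2+\E\|\D F\|_\F^2 ;
\end{equation}
see \cite[Proposition 1.3.1]{Nua06}. We use this in place of a Taylor expansion. The field $F_2$ below corresponds to the mixed trace of \cite{CK26}.

\begin{lem}\label{lem:accept}
Let $k\ge\max\{\kappa(x),p\}$ and $\eta\le c_1p^{-4}k^{-1/2}$, for a small universal $c_1$. With probability at least $0.99$ over $x'\sim\gamma_x$, we have $x'\in\inter\K$ and $|\log(\gamma_{x'}(x)/\gamma_x(x'))|\le0.01$.
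\end{lem}

\begin{proof}
Normalize $g(x)=I$, and write $x'=x+\eta h$ with $h\sim\mathsf N(0,I)$. Put $\rho=\eta p^4\sqrt k\le c_1$ and $\zeta_i=\langle\hat u_i,h\rangle$. We have $\E\|\zeta\|_\infty^2\lesssim p$, and so $\E|h|_x^2\le\E\|\zeta\|_\infty^2+\kappa(x)\lesssim k$. Choose $b_0=C\sqrt k\ge1$ with $\mathbb P(|h|_x\ge b_0)\le10^{-3}$.

On $\mathcal D=\{|h|_x\le2b_0\}$ we have $|\eta h|_x\le r_0$, so $x'\in\inter\K$. Define
\[
\varphi_i(h)=e^{z_i(x')-z_i(x)}-1,\qquad E=g(x')-I=\sum_i\varphi_iu_iu_i^\T .
\]
Lemma~\ref{lem:hol} gives, on $\mathcal D$,
\[
\|E\|_\F\le\|\varphi\|_*\lesssim\rho/p^2,\qquad|\nabla\varphi_i|\lesssim\eta p^2,\qquad\|\nabla^2\varphi_i\|\lesssim\eta^2p^6 .
\]
Consequently,
\[
2\log\frac{\gamma_{x'}(x)}{\gamma_x(x')}=\log\det(I+E)-h^\T Eh=-(h^\T Eh-\tr E)+O(\rho^2).
\]

Let $F_1=Eh$ and $F_2=\sum_i\langle u_i,\nabla\varphi_i\rangle u_i$. Then $\Div F_1=\tr E+\langle h,F_2\rangle$, and therefore
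\[
h^\T Eh-\tr E=\partial^*(F_1+F_2)+\Div F_2 .
\]
The last term is $\sum_iu_i^\T\nabla^2\varphi_i\,u_i=O(\eta^2p^6k)=O(\rho^2)$. By \eqref{eq:frame}, on $\mathcal D$,
\begin{align*}
|F_1|^2&\le\|\varphi\|_w^2\|\zeta\|_\infty^2,&
\|\D F_1\|_\F^2&\le2\|E\|_\F^2+2\sum_iw_i\zeta_i^2|\nabla\varphi_i|^2,\\
|F_2|^2&\le\sum_iw_i|\nabla\varphi_i|^2,&
\|\D F_2\|_\F^2&\le\sum_iw_i\|\nabla^2\varphi_i\|^2 .
\end{align*}
Each right side, restricted to $\mathcal D$, has expectation $O(\rho^2)$.

The cutoff $\chi(h)=\min\{1,(2-|h|_x/b_0)_+\}$ is $1$-Lipschitz and supported in $\mathcal D$. So \eqref{eq:skor} gives $\E(\partial^*F)^2\lesssim\rho^2$ for $F=\chi\cdot(F_1+F_2)$. On $\{|h|_x<b_0\}$ we have $\partial^*F=\partial^*(F_1+F_2)$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:overlap}
Let $P$ be the lazy Dikin kernel, with $k\ge p$ and $\eta$ as in Lemma~\ref{lem:accept}. If $\kappa(x),\kappa(x')\le k$ and $\|x'-x\|_{g(x)}\le c_2\eta$ for a small universal $c_2$, then $\dtv(P(x,\cdot),P(x',\cdot))\le0.8$.
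\end{lem}

\begin{proof}
By Lemma~\ref{lem:hol} and \eqref{eq:frame}, $\|g(x)^{-1/2}g(x')g(x)^{-1/2}-I\|_\F\lesssim c_2p^2\eta$. Pinsker's inequality then gives $\dtv(\gamma_x,\gamma_{x'})\le0.01$. The rest of the argument is symmetric in $x$ and $x'$, so assume $\Theta(x)\le\Theta(x')$.

Let $B$ be the set of proposals that lie in $\{\Theta\le\Theta(x)\}$ and satisfy the conclusion of Lemma~\ref{lem:accept} from both $x$ and $x'$. Then $\gamma_x(B)\ge0.5-0.03$. Every proposal in $B$ is accepted from either point with probability at least $e^{-0.01}$. The lazy kernels thus share mass at least $\frac12e^{-0.01}(0.47-0.01)>0.2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $k$ from Corollary~\ref{cor:typical}. The step size in the theorem is of order $p^{-4}k^{-1/2}$, and it satisfies Lemma~\ref{lem:accept} when $c$ is small. Let $\Omega=\{\bar\nu\le k\}$. For a set $B$ with $\pi(B)\le1/2$, put $\mathcal Q=\int_BP(x,B^c)\,d\pi$ and
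\[
B_1=\{x\in B\cap\Omega:P(x,B^c)<0.1\},\qquad B_2=\{x\in\Omega\setminus B:P(x,B)<0.1\}.
\]
Let $B_3$ be the rest of $\inter\K$. By reversibility, $\pi(B_3)\le20\mathcal Q+\delta_0$.

By Lemma~\ref{lem:overlap} and Corollary~\ref{cor:typical}, $\mathsf n_x(x'-x)\ge\varrho:=c_2\eta/\sqrt k$ for all $x\in B_1$ and $x'\in B_2$. If $\pi(B_3)\le\pi(B)/2$, then $\pi(B_1)\ge\pi(B)/2$ and $\pi(B_2)\ge1/4$. So Lemma~\ref{lem:iso}(a) gives $\pi(B_3)\gtrsim\varrho\,\pi(B)$, and this bound is trivial if $\pi(B_3)>\pi(B)/2$. Hence
\[
\mathcal Q\ge\Phi\,\pi(B)-\delta_0\qquad\text{with}\qquad\Phi^{-1}\asymp kp^4\asymp j\log^5m .
\]

Take $s=\eps/(4M^2)$. Then $\delta_0\le\Phi s$ once $C_0$ is large. By Lemma~\ref{lem:LS}, $\dtv(\pi_N,\pi)\le\eps/(2M)$ for $N\ge C\Phi^{-2}\log(M/\eps)$. Finally $\pi_N\le M\pi$, so $\chi^2(\pi_N\,\|\,\pi)\le2M\,\dtv(\pi_N,\pi)\le\eps$. \qed

\section{Lower bounds}

This section proves Theorem~\ref{thm:lower}. From \S2.2 we use only \eqref{eq:basic}, which holds for every $p\ge4$. Write points of the cube as $(t,y_1,\dots,y_{d-1})$, and set
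\[
\sigma=\tfrac1{100}\max\{(1+\lambda)^{-1/2},d^{-2/3}\},\qquad\nu=d\sigma,\qquad\beta=\frac\sigma{10p}.
\]
To the $2d$ facets we add the redundant constraints $y_i+\beta t\ge0$.

\paragraph{Reduction to one step.}
Let $\mathcal J=\E(t_1-t_0)^2$ for the stationary chain. By the spectral theorem, $\E(t_N-t_0)^2\le N\mathcal J$. Start from $\pi$ conditioned on $t\le1/2$, which is $2$-warm. If $\dtv(\pi_N,\pi)\le1/8$, then $t_N\ge3/4$ with probability at least $1/8$. This forces $N\ge1/(256\mathcal J)$. It remains to bound $\mathcal J$ from above.

\paragraph{The proposal.}
Let $v_i,v_i',v_i''$ be the weights of the constraints $y_i\ge0$, $y_i+\beta t\ge0$ and $y_i\le1$. The $y$-block of $g$ is diagonal, and
\[
g_{ii}=\lambda+\frac{v_i}{y_i^2}+\frac{v_i'}{(y_i+\beta t)^2}+\frac{v_i''}{(1-y_i)^2},\qquad g_{ti}=\frac{\beta v_i'}{(y_i+\beta t)^2}.
\]
For $G=g^{-1}$, \eqref{eq:basic} gives $1/g_{ii}\le G_{ii}\le y_i^2$ and $G_{tt}\le1$. Let $(\Delta_t,\Delta_1,\dots,\Delta_{d-1})$ be the proposed increment. Given $\Delta_t$, the $\Delta_i$ are independent Gaussians, with variances $\eta^2/g_{ii}$ and with means at most $\beta|\Delta_t|$ in absolute value.

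Let $I=\{i:\sigma\le y_i\le2\sigma\}$ and $I'=\{i:y_i\le3\sigma\}$. Outside a set of measure $Ce^{-c\nu}$ we have $|I|\ge\nu/2$ and $|I'|\le4\nu$. Since $\nu\ge d^{1/3}/100$, that set is negligible, and we assume these bounds from now on. We also record an observation.
\begin{itemize}
\item[($*$)] If $\eta^2/g_{ii}\gtrsim\sigma^2$ for all $i\in I$, the proposal lies in $\K$ with probability at most $e^{-c\nu}$.
\end{itemize}
Indeed, given $|\Delta_t|\le1$, each coordinate $i\in I$ becomes negative independently with probability at least a constant.

\paragraph{The case $1+\lambda>d^{4/3}$.}
Here $g_{ii}\lesssim\lambda$ for $i\in I$. If $\eta^2\ge\lambda d^{-4/3}$, then ($*$) applies. Otherwise $\mathcal J\le\eta^2/\lambda\le d^{-4/3}$.

\paragraph{The case $1+\lambda\le d^{4/3}$.}
Now $\lambda\sigma^2\le10^{-4}$. For $i\in I$ we have $g_{ii}\le4/y_i^2$, so $G_{ii}\ge1/g_{ii}\ge\sigma^2/4$. Also $1\le g_{ii}y_i^2\le v_i+v_i'+0.01$. By \eqref{eq:metric},
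\[
\Bigl(\frac{v_i'}{v_i}\Bigr)^{1/(p-2)}=\frac{\|e_i+\beta e_t\|_G}{\|e_i\|_G}\cdot\frac{y_i}{y_i+\beta t}\in\Bigl[1-\frac{3\beta}\sigma,\,1+\frac{3\beta}\sigma\Bigr].
\]
Thus $v_i'/v_i\in[1/2,2]$, and $v_i,v_i'\ge1/4$. For every $h$ it follows that
\[
\|h\|_g^2\ge\lambda h_t^2+\frac1{36\sigma^2}\sum_{i\in I}\bigl(h_i^2+(h_i+\beta h_t)^2\bigr)\gtrsim\Bigl(\lambda+\frac\nu{p^2}\Bigr)h_t^2 .
\]
So $G_{tt}\lesssim p^2/(\lambda+\nu)$. If $\eta^2\le C'\log d/\nu$, we conclude that
\begin{equation}\label{eq:jump}
\mathcal J\lesssim\frac{p^2\log d}{\nu(\lambda+\nu)}\lesssim\frac{p^2\log d}{d\sqrt{1+\lambda}+d^2/(1+\lambda)} .
\end{equation}
The last denominator is at least $d^{4/3}$, and at least $d^2$ when $\lambda=0$. If $\eta\ge1$, then ($*$) applies.

It remains to treat $C'\log d/\nu<\eta^2<1$. Consider the convex function $f(y)=\sigma^{-2}\sum_i(3\sigma-y_i)_+^2$. By reversibility, the stationary chain moves with probability at most $2\,\mathbb P(f(y+\Delta)\le f(y))$. We have
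\[
f(y+\Delta)-f(y)\ge\langle\nabla f(y),\Delta\rangle+\sum_{i\in I}\min\{\Delta_i^2/\sigma^2,1\}.
\]
The first term is a centered Gaussian. The gradient is supported on $I'$, with entries at most $6/\sigma$ in absolute value. Conditioning on $\Delta_t$ bounds the variance of this term by
\[
\sum_{i\in I'}\frac{36\eta^2y_i^2}{\sigma^2}+\Bigl(\frac{6\beta|I'|}\sigma\Bigr)^2\eta^2G_{tt}\lesssim\eta^2\nu .
\]
Given $\Delta_t$, the events $|\Delta_i|\ge\eta\sigma/4$ for $i\in I$ are independent, and each has probability at least $1/2$. So the second term is at least $c\eta^2\nu$, except with probability $e^{-c\nu}$. The chain therefore moves with probability $O(e^{-c\nu}+e^{-c\eta^2\nu})$, which is $O(d^{-3})$ for $C'$ large. Hence \eqref{eq:jump} holds for every $\eta$, and the theorem follows. \qed

\section{Adding momentum}

Fix an admissible pair, and take $k$ from Corollary~\ref{cor:typical}. Let
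\[
H(x,\xi)=\Theta(x)+\tfrac12\log\det g(x)+\tfrac12\xi^\T g(x)^{-1}\xi .
\]
With $h=g^{-1}\xi$, Hamilton's equations are $\dot x=h$ and
\begin{equation}\label{eq:force}
\langle\dot\xi,f\rangle=-\langle\theta,f\rangle-\tfrac12\tr(g^{-1}\D g[f])+\tfrac12h^\T\D g[f]\,h\qquad(f\in\R^d).
\end{equation}
The metric is complete, because $\|h\|_g\ge\|A_xh\|_\infty$. By \eqref{eq:basic}, $\log\det g$ is bounded below, so conservation of $H$ bounds the speed. Hence the flow exists for all time. It preserves the probability measure $\mu\propto e^{-H}$, whose $x$-marginal is $\pi$.

The kernel $P_H$ draws $\xi\sim\mathsf N(0,g(x))$, follows the flow for an independent $\mathrm{Exp}(1)$ time, and returns the position.

\subsection{Exact trajectories}

\begin{lem}\label{lem:gap}
The kernel $P_H$ is $\pi$-reversible. If $\E_\pi f=0$, $\|f\|_\infty\le M$ and $\|f\|_2\ge\eps$, then
\[
\|P_Hf\|_2^2\le\Bigl(1-\frac c{kp^4}\Bigr)\|f\|_2^2 .
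\]
\end{lem}

\begin{proof}
Let $\Lv$ be the skew-adjoint generator of the flow on $L^2(\mu)$, and let $\Pi$ average out $\xi$. The flip $\xi\mapsto-\xi$ reverses the flow, so on functions of $x$,
\[
P_H=\Pi(1-\Lv)^{-1}=\Pi(1+\Lv)^{-1}=\Pi(1-\Lv^2)^{-1}.
\]
Thus $P_H$ is self-adjoint and $0\preceq P_H\preceq1$. It suffices to bound from below
\[
\mathcal E(f)=\langle f,(1-P_H)f\rangle=\bigl\langle f,-\Lv^2(1-\Lv^2)^{-1}f\bigr\rangle .
\]
For $\phi\in C_c^\infty(\inter\K)$, the spectral theorem and Cauchy--Schwarz give
\begin{equation}\label{eq:dual}
\langle f,\Lv^2\phi\rangle^2\le\mathcal E(f)\,\bigl(\|\Lv\phi\|_2^2+\|\Lv^2\phi\|_2^2\bigr).
\end{equation}

\emph{Step 1: a Bochner inequality.}
Let $X=g^{-1}\nabla\phi$, and define
\[
\Delta_\pi\phi=\Div X-\langle\theta,X\rangle,\qquad\mathcal I(\phi)=\E_\pi\|X\|_g^2=\langle\phi,-\Delta_\pi\phi\rangle .
\]
Then $\Lv\phi=\langle X,\xi\rangle$, so $\|\Lv\phi\|_2^2=\mathcal I(\phi)$. At a fixed $x$, use linear coordinates with $g(x)=I$. By \eqref{eq:force},
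\[
\Lv^2\phi=\Delta_\pi\phi+h^\T Yh-\tr Y,\qquad Y=\sym\D X+\tfrac12\D g[X].
\]
Hence $\Pi\Lv^2\phi=\Delta_\pi\phi$ and $\|\Lv^2\phi\|_2^2=\|\Delta_\pi\phi\|_2^2+2\E_\pi\|Y\|_\F^2$.

Differentiating $gX=\nabla\phi$ shows that $\D X+Z$ is symmetric, where $Z=\sum_i\langle u_i,X\rangle u_i\nabla z_i^\T$. By \eqref{eq:frame} and Lemma~\ref{lem:hol}, both $\|Z\|_\F$ and $\|\D g[X]\|_\F$ are $O(p^2|X|)$. The antisymmetric part of $\D X$ is therefore $O(p^2|X|)$ in Frobenius norm, and
\[
\|Y\|_\F^2\le2\tr\bigl((\D X)^2\bigr)+Cp^4\|X\|_g^2 .
\]
The right side does not depend on the linear coordinates. As $\Theta$ is affine, two integrations by parts give $\E_\pi\tr((\D X)^2)=\|\Delta_\pi\phi\|_2^2$. So \eqref{eq:dual} becomes
\begin{equation}\label{eq:dual2}
\langle f,\Delta_\pi\phi\rangle^2\lesssim\mathcal E(f)\,\bigl(\|\Delta_\pi\phi\|_2^2+p^4\mathcal I(\phi)\bigr).
\end{equation}

\emph{Step 2: the test function.}
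By Corollary~\ref{cor:typical}, $\mathsf n_x^*(\nabla\phi)\le\sqrt{\bar\nu(x)}\,\|X\|_g$. Let $s=4\LL$ and $1/r=1/2+1/s$. The same corollary gives
\[
\|\sqrt{\bar\nu}\|_s\lesssim\sqrt k+\sqrt d\,\delta_0^{1/s}\lesssim\sqrt k .
\]
By Lemma~\ref{lem:iso}(b) and H\"older's inequality, $\|\phi-\med\phi\|_r\lesssim\sqrt{k\,\mathcal I(\phi)}$. For the conjugate exponent $r'$, we have $\|f\|_{r'}\le\|f\|_2(M/\eps)^{2/s}\le e\|f\|_2$. Therefore
\begin{equation}\label{eq:hminus}
\langle f,\phi\rangle^2\lesssim k\,\|f\|_2^2\,\mathcal I(\phi).
\end{equation}

Since $g$ is complete, $\Delta_\pi$ is essentially self-adjoint on $C_c^\infty(\inter\K)$ \cite[Corollary 3.2.2]{BGL14}. So \eqref{eq:dual2} and \eqref{eq:hminus} extend to its domain. It has a spectral gap, by Lemma~\ref{lem:iso}(b) with $r=2$ and the boundedness of $\bar\nu$. We may thus solve $-\Delta_\pi\phi=f$. Then $\mathcal I(\phi)=\langle f,\phi\rangle$, and \eqref{eq:hminus} gives $\mathcal I(\phi)\lesssim k\|f\|_2^2$. Now \eqref{eq:dual2} yields $\|f\|_2^2\lesssim kp^4\mathcal E(f)$.
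\end{proof}

\subsection{Numerical trajectories}

The next lemma is proved in \S\ref{app:ode}.

\begin{lem}\label{lem:implement}
Let $\delta_0\le\delta\le1/m$. There are a $\pi$-reversible kernel $J$ and a kernel $\widehat P$, computable with $\sqrt k\,\polylog(1/\delta)$ evaluations of the Hamiltonian vector field, such that
\[
\int\dtv\bigl(\widehat P(x,\cdot),(P_HJ)(x,\cdot)\bigr)\,d\pi\le\delta\sqrt k\,\polylog(1/\delta).
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:hmc}]
Consider the chain with kernel $P_H$ or $P_HJ$. Its laws remain $M$-warm, and $J$ is a contraction on $L^2(\pi)$. Apply Lemma~\ref{lem:gap} to $f=d\pi_n/d\pi-1$. After $N=O(kp^4\LL)=\Ot(j)$ steps we have $\|f\|_2\le\eps$, so the total variation distance is at most $\eps/2$.

Replacing $P_HJ$ by $\widehat P$ changes the final law by at most $NM\delta\sqrt k\,\polylog(1/\delta)$. This is at most $\eps/2$ for $\delta=e^{-C\LL}$, and this $\delta$ is at least $\delta_0$ when $C_0$ is large. The total number of evaluations is $\Ot(N\sqrt k)=\Ot(j^{3/2})$.
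\end{proof}

\appendix
\section{Deferred proofs}

\subsection{Mixed isoperimetry}\label{app:iso}

\begin{proof}[Proof of Lemma~\ref{lem:iso}]
(a) Rescale so that $\cpi=1$. By inner regularity we may assume that $B_1$ and $B_2$ are compact. We first prove the inequality for the measures $\pi^y\propto e^{-|x-y|^2/2}\pi$. By the localization lemma \cite{LS93,KLS95}, it suffices to treat a $1$-strongly log-concave probability measure $\nu$ on a segment in $\K$. Let $F$ be its distribution function.

Call $(a,a')$ a \emph{gap} if it lies in $B_3$ and has one endpoint in each of $B_1$ and $B_2$. We claim that every gap satisfies
\[
\nu((a,a'))\ge c\varrho\,F(a)(1-F(a')).
\]
If $a'-a\ge\varrho$, this follows from the Cheeger bound $F'\ge c\min\{F,1-F\}$ for strongly log-concave measures \cite{BGL14}. Otherwise the endpoints $x\in B_1$ and $x'\in B_2$ satisfy $\|A_x(x'-x)\|_\infty\ge\varrho$. Their cross-ratio distance in $\K$ is then at least $\varrho$, and the claim is the cross-ratio inequality \cite[Theorem 2.5]{LV07} in dimension one.

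Every pair of points in $B_1\times B_2$ is separated by a gap. Summing over gaps gives $\nu(B_3)\ge c\varrho\,\nu(B_1)\nu(B_2)$, and so the same inequality holds for $\pi^y$.

The measures $\pi^Y$ are the conditional laws in Lemma~\ref{lem:known}(c). Applying that lemma to $\mathbf 1_{B_1}$,
\[
\tfrac12\pi(B_1)\pi(B_2)\le\E\bigl[\pi^Y(B_1)\bigl(\pi^Y(B_2)+\pi^Y(B_3)\bigr)\bigr]\le\Bigl(\frac1{c\varrho}+1\Bigr)\pi(B_3).
\]

(b) Let $\psi$ be $C^1$ and constant outside a compact subset of $\inter\K$. Put $\psi_\varrho(x)=\sup\{\psi(x'):\mathsf n_x(x'-x)<\varrho\}$. Apply (a) to $B_1=\{\psi_\varrho\le t\}$ and $B_2=\{\psi>t\}$, integrate over $t$, and let $\varrho\to0$. This gives $\E|\psi-\med\psi|\lesssim\E\,\mathsf n_x^*(\nabla\psi)$. Now take $\psi=\operatorname{sign}(\phi-\med\phi)\,|\phi-\med\phi|^r$ and use H\"older's inequality.
\end{proof}

\subsection{Integration of the Hamiltonian flow}\label{app:ode}

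We measure perturbations $(f,f')$ of a phase point $(x,\xi)$ in the norm $(\|f\|_{g(x)}^2+\|f'\|_{g(x)^{-1}}^2)^{1/2}$. Along a trajectory, the logarithm of the norm of a solution of the linearized equation grows at rate at most
\[
\Gamma(x,\xi)=\|\nabla^2H\|+\|\D g[h]\|,
\]
computed in linear coordinates with $g(x)=I$.

\begin{lem}\label{lem:sens}
$\E_\mu\exp(c\,\Gamma/p^6)\lesssim m$.
\end{lem}

\begin{proof}
Fix $x$ with $g(x)=I$, so that $h\sim\mathsf N(0,I)$, and put $\zeta_i=\langle\hat u_i,h\rangle$. We have $\|\D g[h]\|\le\|\D z[h]\|_\infty$, and each $\D z_i[h]$ is Gaussian with standard deviation $O(p^2)$.

For a unit vector $f$, write $z'=\D z[f]$ and $z''=\D^2z[f,f]$. Then $H_{\xi\xi}=I$, and $|H_{\xi x}f|=|\D g[f]h|\le\|\zeta\|_\infty\|z'\|_w\lesssim p^2\|\zeta\|_\infty$. Moreover,
\[
H_{xx}[f,f]=\tfrac12\sum_iw_i(1-\zeta_i^2)\bigl(z_i''+(z_i')^2\bigr)-\tfrac12\|\D g[f]\|_\F^2+|\D g[f]h|^2 .
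\]
Every term except the one containing $z''$ is $O(p^4(1+\|\zeta\|_\infty^2))$.

Below, squares of vectors are entrywise. Differentiating \eqref{eq:fixed} twice gives $(I+qS)z''=y$, where
\[
y_i=p(A_xf)_i^2+q\Bigl(2|\D g[f]\hat u_i|^2-\bigl(\hat u_i^\T\D g[f]\hat u_i\bigr)^2-\bigl(S(z')^2\bigr)_i\Bigr).
\]
Thus $\sum_iw_i|y_i|\le p+4q\|z'\|_w^2\lesssim p^5$. Since $S$ is self-adjoint on $\ell^2(w)$, the remaining term is $O(p^5\|\chi\|_\infty)$, where
\[
\chi=(I+qS)^{-1}(1-\zeta^2)=1-\zeta^2-qS(I+qS)^{-1}(1-\zeta^2).
\]
The operator $S(I+qS)^{-1}$ has norm at most $1$ from $\ell^2(w)$ to $\ell^\infty$. So each coordinate of $S(I+qS)^{-1}(1-\zeta^2)$ has the form $\sum_lw_l\alpha_l(1-\zeta_l^2)$ with $\|\alpha\|_w\le1$. By \eqref{eq:frame}, this equals $\tr Y-h^\T Yh$ for a matrix with $\|Y\|_\F\le1$.

Altogether, $\Gamma/p^6$ is at most a constant times one plus the maximum of $3m$ random variables with uniformly subexponential tails. This proves the lemma.
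\end{proof}

Let $k_1=C(k+\log(1/\delta))$. Call $(x,\xi)$ \emph{tame} if
\[
\kappa(x)\le k_1,\qquad\|\theta\|_{g^{-1}}\le k_1,\qquad|h|_x^2\le k_1,\qquad\|h\|_g^2\le dk_1 .
\]
Under $\mu$, a point is tame with probability $1-O(\delta)$. The first condition follows from Corollary~\ref{cor:typical}. The last two follow from Gaussian concentration, since $|\cdot|_x\le\|\cdot\|_g$ and $\E|h|_x^2\lesssim\kappa(x)+p$. For the second we use \eqref{eq:theta}. In case (i), $\|\theta\|_{g^{-1}}\le\Theta(x)$, because the unit Dikin ellipsoid lies in $\K$. In case (ii), $|\theta|^2\le\Var_\pi\Theta\lesssim d^2$, so $\|\theta\|_{g^{-1}}\lesssim d/\sqrt\lambda\lesssim j$.

Below, $\mathsf Q$ denotes quantities bounded by a fixed polynomial in $m$ and $\log(1/\delta)$. Let $\Phi_t$ be the exact flow, and let $Y_n(t)$ be the result of $n$ Euler steps of length $t/n$. We use the extrapolation
\[
\widehat\Phi_t=\sum_{n=1}^D\alpha_nY_n(t),\qquad\alpha_n=\prod_{l\le D,\ l\ne n}\frac n{n-l}.
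\]
It takes $O(D^2)$ evaluations, and it agrees with $\Phi_t$ through order $t^D$ \cite[\S II.9]{HNW93}. Also $\sum_n\alpha_n=1$, and
\[
\sum_n|\alpha_n|\le\frac{D^D}{D!}\sum_n\binom{D-1}{n-1}\le(2e)^D .
\]

\begin{lem}\label{lem:step}
Let $\tau=cp^{-4}k_1^{-1/2}$ and $0\le t\le\tau$. Within distance $r_0/4$ of a tame point, and in the norm at that point, $\|\widehat\Phi_t-\Phi_t\|\le\mathsf Q\,2^{-D}$ and $\|\D^2\Phi_t\|\le\mathsf Q$. During this time the metric changes by at most a constant factor.
\end{lem}

\begin{proof}
Normalize $g(x)=I$ at the tame point $(x,\xi)$, so that $\xi=h$. Consider the complex neighborhood
\[
\mathcal B=\{(x',\xi'):|x'-x|_x\le r_0,\ |\xi'-\xi|\le\sqrt{k_1}\}.
\]
By Lemma~\ref{lem:hol}, the vector field is holomorphic on $\mathcal B$. There $g(x')=I+E$, with $\|E\|\le1/2$ and $|E\xi'|\le|U\xi'|\le|\xi'|_x\le2\sqrt{k_1}$. Hence the velocity $h'=\xi'-(I+E)^{-1}E\xi'$ satisfies $|h'|_x\le6\sqrt{k_1}$ and $|h'|\le\mathsf Q$.

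For a unit vector $f$, we have $\D g(x')[f]=\sum_iy_iu_iu_i^\T$ with $\|y\|_\infty\lesssim p^2$. So \eqref{eq:force} gives
\[
|\dot\xi|\lesssim|\theta|+p^2\bigl(\kappa(x)+|h'|_x^2\bigr)\lesssim p^2k_1 .
\]
Start in the concentric copy of $\mathcal B$ of half the size. For complex $|t|\le4e\tau$, the exact solution and all Euler polygons then stay in $\mathcal B$. They are holomorphic in $t$ and in the starting point, and they move by at most $\mathsf Q$.

Thus $\widehat\Phi_t-\Phi_t$ is bounded by $\mathsf Q(2e)^D$ on this disc, and it vanishes to order $D+1$ at $t=0$. The Schwarz lemma gives the first bound. Cauchy's estimate gives the second.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:implement}]
Let $J$ be the non-lazy Dikin kernel with step size $\eta_1=\delta/\mathsf Q$. The kernel $\widehat P$ draws $\xi$ and the time $T$ as $P_H$ does. It applies $\widehat\Phi_{T/n_1}$ a total of $n_1=\lceil T/\tau\rceil$ times, reaching a position $\hat x$, and returns a sample of $\mathsf N(\hat x,\eta_1^2g(\hat x)^{-1})$. It aborts if $T>\log(1/\delta)$ or if any point it uses leaves $\inter\K$.

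Start from $\mu$, and condition on $T\le\log(1/\delta)$. The exact trajectory is stationary. So, except with probability $O(n_1\delta)$, it is tame at all $n_1+1$ grid times. By Lemma~\ref{lem:sens} and Jensen's inequality, except with probability $O(\delta)$,
\[
\log\mathsf A:=\int_0^T\Gamma\,dt\lesssim Tp^6\log(m/\delta).
\]

Let $\mathsf e_n$ be the error at the $n$th grid time, so $\mathsf e_0=0$. As long as $\|\mathsf e_n\|\le r_0/4$, Lemma~\ref{lem:step} gives
\[
\mathsf e_{n+1}=\D\Phi_{T/n_1}\,\mathsf e_n+O\bigl(\mathsf Q(\|\mathsf e_n\|^2+2^{-D})\bigr),
\]
with the derivative taken along the exact trajectory. Products of consecutive derivatives have norm at most $\mathsf A$. Hence
\[
\|\mathsf e_n\|\le\mathsf A\mathsf Q\sum_{l<n}\bigl(\|\mathsf e_l\|^2+2^{-D}\bigr).
\]
For a suitable $D=\polylog(1/\delta)$, induction gives $\|\mathsf e_n\|\le2n_1\mathsf A\mathsf Q\,2^{-D}\le\delta\eta_1$ for all $n\le n_1$.

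Let $x_T$ be the exact endpoint, which is tame. By Lemma~\ref{lem:hol} and Pinsker's inequality, the Gaussians of step size $\eta_1$ at $\hat x$ and at $x_T$ are within $O(\delta)$ in total variation. By Lemma~\ref{lem:hol} again, the logarithm of the Metropolis ratio of $J$ at $x_T$ is at most $\mathsf Q\eta_1$ in absolute value, except with probability $\delta$. So, if the denominator in $\eta_1$ is large enough, $J$ rejects with probability $O(\delta)$. This couples $\widehat P$ with $P_HJ$ up to a failure probability of $\delta\sqrt k\,\polylog(1/\delta)$. The cost is $O(n_1D^2)=\sqrt k\,\polylog(1/\delta)$ evaluations.
\end{proof}

\begin{thebibliography}{CDWY18}\small

\bibitem[BGL14]{BGL14} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem[BSW18]{BSW18} F.~Besau, C.~Sch\"utt and E.~Werner. Flag numbers and floating bodies. arXiv:1805.11287.

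\bibitem[CCSW22]{CCSW22} Y.~Chen, S.~Chewi, A.~Salim and A.~Wibisono. Improved analysis for a proximal algorithm for sampling. COLT, 2022.

\bibitem[CDWY18]{CDWY18} Y.~Chen, R.~Dwivedi, M.~Wainwright and B.~Yu. Fast MCMC sampling algorithms on polytopes. \emph{J. Mach. Learn. Res.}, 2018.

\bibitem[CK26]{CK26} Y.~Chen and Y.~Kook. On two proofs of $d^2$ mixing of weighted Dikin walks. arXiv:2608.28566.

\bibitem[CLW23]{CLW23} Y.~Cao, J.~Lu and L.~Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.}, 2023.

\bibitem[CMM17]{CMM17} M.~Cohen, C.~Musco and C.~Musco. Input sparsity time low-rank approximation via ridge leverage score sampling. SODA, 2017.

\bibitem[DNT08]{DNT08} A.~Deza, E.~Nematollahi and T.~Terlaky. How good are interior point methods? Klee--Minty cubes tighten iteration-complexity bounds. \emph{Math. Program.}, 2008.

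\bibitem[EL24]{EL24} A.~Eberle and F.~L\"orler. Non-reversible lifts of reversible diffusion processes and relaxation times. \emph{Probab. Theory Related Fields}, 2024.

\bibitem[FPT20]{FPT20} A.~Frieze, W.~Pegden and T.~Tkocz. Random volumes in $d$-dimensional polytopes. arXiv:2002.11693.

\bibitem[GKV24]{GKV24} K.~Gatmiry, J.~Kelner and S.~Vempala. Sampling polytopes with Riemannian HMC: faster mixing via the Lewis weights barrier. COLT, 2024.

\bibitem[GSTY26]{GSTY26} A.~Gu, B.~Shi, K.~Tian and H.~Yang. Polytope sampling at the speed of isoperimetry. arXiv:2610.23775.

\bibitem[HNW93]{HNW93} E.~Hairer, S.~N{\o}rsett and G.~Wanner. \emph{Solving Ordinary Differential Equations I}. 2nd ed., Springer, 1993.

\bibitem[JC24]{JC24} M.~Jiang and Y.~Chen. Regularized Dikin walks for sampling truncated logconcave measures, mixed isoperimetry and beyond worst-case analysis. arXiv:2412.11303.

\bibitem[JLLV26]{JLLV26} H.~Jia, A.~Laddha, Y.~T.~Lee and S.~Vempala. Reducing isotropy and volume to KLS: faster rounding and volume algorithms. 2026.

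\bibitem[KL25]{KL25} B.~Klartag and J.~Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. \emph{Geom. Funct. Anal.}, 2025.

\bibitem[Kla23]{Kla23} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inven. Anal.}, 2023.

\bibitem[KLS95]{KLS95} R.~Kannan, L.~Lov\'asz and M.~Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.}, 1995.

\bibitem[KN12]{KN12} R.~Kannan and H.~Narayanan. Random walks on polytopes and an affine interior point method for linear programming. \emph{Math. Oper. Res.}, 2012.

\bibitem[KO25]{KO25} B.~Klartag and O.~Ordentlich. The strong data processing inequality under the heat flow. \emph{IEEE Trans. Inform. Theory}, 2025.

\bibitem[Koo26]{Kook26} Y.~Kook. Beyond the $d^{2.5}$-mixing bound for Dikin walks on polytopes. arXiv:2607.13943.

\bibitem[KV24]{KV24} Y.~Kook and S.~Vempala. Gaussian cooling and Dikin walks: the interior-point method for logconcave sampling. COLT, 2024.

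\bibitem[LLV20]{LLV20} A.~Laddha, Y.~T.~Lee and S.~Vempala. Strong self-concordance and sampling. STOC, 2020.

\bibitem[LPST26]{LPST26} Y.~P.~Liu, R.~Peng, A.~Stepin and C.~Tang. Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.

\bibitem[LS93]{LS93} L.~Lov\'asz and M.~Simonovits. Random walks in a convex body and an improved volume algorithm. \emph{Random Structures Algorithms}, 1993.

\bibitem[LS19]{LS19} Y.~T.~Lee and A.~Sidford. Solving linear programs with $\Ot(\sqrt{\mathrm{rank}})$ linear system solves. arXiv:1910.08033.

\bibitem[Lu26]{Lu26} Y.~Lu. Quadratic mixing for the Lee--Sidford Dikin walk. arXiv:2610.22374.

\bibitem[LV07]{LV07} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, 2007.

\bibitem[LV18]{LV18} Y.~T.~Lee and S.~Vempala. Convergence rate of Riemannian Hamiltonian Monte Carlo and faster polytope volume computation. STOC, 2018.

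\bibitem[MV23]{MV23} O.~Mangoubi and N.~Vishnoi. Sampling from structured log-concave distributions via a soft-threshold Dikin walk. NeurIPS, 2023.

\bibitem[Nua06]{Nua06} D.~Nualart. \emph{The Malliavin Calculus and Related Topics}. 2nd ed., Springer, 2006.

\bibitem[SZ26]{SZ26} Song and Zhang. arXiv preprint on $d^2$ mixing of the Lee--Sidford walk, August 2026, as reported in \cite{CK26}.

\end{thebibliography}
\end{document}
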